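\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.54cm]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\title{Harmonic maps from the three-sphere onto manifolds\\ with pinched Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a closed three-manifold whose Ricci curvature exceeds one tenth of its scalar curvature is the image of a harmonic covering map from the round sphere. This answers, for the generators of the third homotopy group of such manifolds, a question of Yau's. The map can be chosen to respect all isometries of the target, and with this requirement the constant $1/10$ is optimal.
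\end{abstract}

\tableofcontents

\section{Introduction}

Let $\varphi:(M,g)\to(N,h)$ be a map between closed Riemannian manifolds. It is called \emph{harmonic} if it is a critical point of the energy $\frac12\int_M|d\varphi|^2$ or, equivalently, if
\[
\tau(\varphi)=\tr_g\nabla d\varphi=0.
\]
Eells--Sampson asked in~\cite{ES} which homotopy classes contain solutions of this equation. They showed that all classes do when $h$ has nonpositive sectional curvature. For positively curved targets, the basic case is the one where $M$ is a round sphere. It appears as Problem~112 in Yau's list~\cite{Yau}.

\begin{problem}\label{prob}
Can the elements of $\pi_i(\mathbb S^n)$ be represented by harmonic maps from the round sphere $\mathbb S^i$? What happens if $\mathbb S^n$ is replaced by a closed Riemannian manifold with finite fundamental group?
\end{problem}

Most of the literature concerns the first question. Smith~\cite{Smith} represented every class in $\pi_n(\mathbb S^n)$ for $n\le7$, and Fu--Hong--Wang~\cite{FHW} recently removed the restriction on~$n$. The group $\pi_3(\mathbb S^2)$ is treated in~\cite{Hopf1,Hopf2}. These works depend on the symmetries of the round target.

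Much less is known about the second question. If $i=2$, the theorem of Sacks--Uhlenbeck~\cite{SaU} provides harmonic generators. If $i\ge3$, the infimum of the energy in each class is zero, so minimisation yields nothing. The strongest general result is due to Karpukhin--Stern~\cite{KS}. In particular, they produce a nonconstant stationary harmonic map from $\mathbb S^3$ to every closed three-manifold of positive Ricci curvature. However, their theorem allows point singularities and does not determine the homotopy class. To our knowledge, harmonic representatives of nonzero classes in $\pi_3(N)$ for three-dimensional $N$ have only been available for highly symmetric metrics, such as ellipsoids~\cite{ER}, and by perturbation arguments; cf.~\cite{EL}.

In this paper, we assume that $N$ is a closed connected three-manifold with
\begin{equation}\label{pinch}
\Ric(h)>\tfrac1{10}S(h)\,h,
\end{equation}
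where $S(h)$ is the scalar curvature. We prove that there is a harmonic covering map $\mathbb S^3\to(N,h)$. Thus, the generators of $\pi_3(N)$ have harmonic representatives, and these are diffeomorphisms when $N$ is simply-connected. No symmetry is required. Condition~\eqref{pinch} holds for every pointwise strictly $1/8$-pinched metric, and it permits some negative sectional curvature.

For surfaces, harmonic diffeomorphisms are constructed with the help of a maximum principle for the Jacobian; see~\cite{SY,JS}. In dimension~3, the Jacobian may vanish even if the harmonic map is injective~\cite{Wood}. Nonvanishing is known for some special classes, such as gradient maps and quasiregular maps; see~\cite{GW,KZ}. We work with maps whose singular values are the sides of a triangle. Section~\ref{sec_tri} attaches a function to such a map, and Section~\ref{sec_local} establishes differential inequalities for this function. They are the main new ingredient of the paper. They keep the triangle from degenerating, and they take the place of stability in the blow-up analysis. In Section~\ref{sec_round}, we prove uniqueness for round targets. Section~\ref{sec_exist} contains the main result, Theorem~\ref{thm_main}. Its proof combines degree theory, estimates by rescaling and the persistence of a nondegeneracy condition along a deformation. This is a familiar scheme; see~\cite[Section~6]{BP} for its use on a prescribed curvature equation.

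The map we construct respects the isometries of~$h$. In Section~\ref{sec_ell}, we show that this conclusion fails for an ellipsoid satisfying the non-strict form of~\eqref{pinch}, so the theorem is sharp. We do not resolve Problem~\ref{prob} for the other classes in $\pi_3(N)$ or for metrics that violate~\eqref{pinch}.

All maps and metrics are smooth unless we specify their regularity. The sphere $\mathbb S^3$ has curvature~1, and $\Delta$ is the trace of the Hessian. The value of the constant $C$ may change from line to line.

\section{Triangular maps}\label{sec_tri}

Let $(M,g)$ and $(N,h)$ be Riemannian three-manifolds, with $g$ of constant curvature~$\kappa$. Consider a map $\varphi:M\to N$. At a given point, choose orthonormal bases $(e_i)$ and $(\bar e_i)$ such that
\[
d\varphi(e_i)=s_i\bar e_i,\qquad s_1\ge s_2\ge s_3\ge0.
\]
We call $\varphi$ \emph{triangular} if $s_1<s_2+s_3$ everywhere. In this case $s_3>0$, so $\varphi$ is a local diffeomorphism. Define
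\[
m=s_1+s_2+s_3,\qquad m_i=m-2s_i,\qquad F=\frac1{m_1}+\frac1{m_2}+\frac1{m_3},\qquad \epsilon=\frac{s_3}{s_1}.
\]
For a triangular map, $0<m_1\le m_2\le m_3$ and $m_1+m_2+m_3=m$. Moreover,
\begin{equation}\label{elem}
F^{-1}<m_1\le s_3,\qquad m_1+m_2=2s_3,\qquad m_3\ge s_1,\qquad 2s_1<m\le3s_1,\qquad mF\ge9.
\end{equation}
The last inequality is an equality only when $s_1=s_2=s_3$.

In order to differentiate $F$, we use a standard description of rotations by quaternions; see, e.g.,~\cite{Horn}. To a $3\times3$ matrix $A$, associate the symmetric matrix
\[
D(A)=\begin{pmatrix}
A_{11}+A_{22}+A_{33}&A_{32}-A_{23}&A_{13}-A_{31}&A_{21}-A_{12}\\
A_{32}-A_{23}&A_{11}-A_{22}-A_{33}&A_{12}+A_{21}&A_{13}+A_{31}\\
A_{13}-A_{31}&A_{12}+A_{21}&A_{22}-A_{11}-A_{33}&A_{23}+A_{32}\\
A_{21}-A_{12}&A_{13}+A_{31}&A_{23}+A_{32}&A_{33}-A_{11}-A_{22}
\end{pmatrix},
\]
with rows and columns numbered from 0 to~3. Let $\mathcal T$ be the open set of matrices $A$ with $\det A>0$ whose singular values satisfy $s_1<s_2+s_3$.

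\begin{lemma}\label{lem_der}
The functions $F$ and $m$ are smooth on $\mathcal T$. At $A=\diag(s_1,s_2,s_3)$, their derivatives in the direction $\dot A$ are given, with $Y=D(\dot A)$, by
\begin{align*}
F'(\dot A)&=\sum_{i=1}^3\frac{Y_{ii}}{m_i^2},&
F''(\dot A,\dot A)&=2\sum_{i=1}^3\frac1{m_i^2}\bigg(\sum_{k=1}^3\frac{Y_{ik}^2}{m_k}-\frac{Y_{i0}^2}{m+m_i}\bigg),\\
m'(\dot A)&=Y_{00},&
m''(\dot A,\dot A)&=2\sum_{i=1}^3\frac{Y_{i0}^2}{m+m_i}.
\end{align*}
\end{lemma}

\begin{proof}
If $R_\xi$ is the rotation defined by a unit quaternion $\xi$, then $\langle D(A)\xi,\xi\rangle=\tr(R_\xi^TA)$. Hence the spectrum of $D(A)$ does not change when $A$ is multiplied by a rotation on either side. For $A\in\mathcal T$, it consists of $\lambda_0=m>0$ and $\lambda_i=-m_i<0$. Thus, $F=\tr\vartheta(D(A))$, where $\vartheta(\lambda)$ equals $-1/\lambda$ for $\lambda<0$ and $0$ for $\lambda>0$. The same formula with $\vartheta(\lambda)=\max\{\lambda,0\}$ gives $m$. In both cases, $\vartheta$ is smooth near the spectrum. By the Daleckii--Krein formula~\cite[Chapter~V]{Bhatia}, the first two derivatives of $\tr\vartheta$ at a diagonal matrix are
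\[
\sum_a\vartheta'(\lambda_a)Y_{aa}\qquad\text{and}\qquad\sum_{a,b}\frac{\vartheta'(\lambda_a)-\vartheta'(\lambda_b)}{\lambda_a-\lambda_b}Y_{ab}^2,
\]
where the quotient means $\vartheta''(\lambda_a)$ if $\lambda_a=\lambda_b$. Substitution completes the proof.
\end{proof}

Suppose now that $\varphi$ is harmonic and triangular. Put $B^a_{ik}=h(\nabla d\varphi(e_i,e_k),\bar e_a)$. Then
\begin{equation}\label{sym}
B^a_{ik}=B^a_{ki},\qquad B^a_{11}+B^a_{22}+B^a_{33}=0.
\end{equation}
Denote by $K_{ik}$ the sectional curvature of $h$ on $\bar e_i\wedge\bar e_k$, and write $\Ric_i=\Ric(h)(\bar e_i,\bar e_i)$. According to the Bochner formula~\cite{ES}, the diagonal entries of $\Delta d\varphi$ are $s_i\big(2\kappa-\sum_{k\ne i}K_{ik}s_k^2\big)$. Therefore, if $\Phi$ is $F$ or $m$, the chain rule yields
\begin{equation}\label{bochner}
\Delta\Phi=\sum_{k=1}^3\Phi''(\nabla_kd\varphi,\nabla_kd\varphi)+2\kappa\sum_{i=1}^3s_i\partial_i\Phi+\mathcal R\Phi.
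\end{equation}
Here, $\partial_i=\partial/\partial s_i$ and
\[
\mathcal R=-\sum_{i<k}K_{ik}\big(s_k^2s_i\partial_i+s_i^2s_k\partial_k\big).
\]
Since $F$ is homogeneous of degree $-1$, the function $f=\log F$ satisfies
\begin{equation}\label{eq_f}
\Delta f=\Gamma+q-2\kappa,\qquad
\Gamma=\frac1F\sum_{k=1}^3F''(\nabla_kd\varphi,\nabla_kd\varphi)-|\nabla f|^2,\qquad q=\frac{\mathcal RF}F.
\end{equation}

\section{Local estimates}\label{sec_local}

We keep the notation of Section~\ref{sec_tri}. Let $\delta$ be the diameter of the circle circumscribed about the triangle with sides $s_1,s_2,s_3$. Then $\delta\ge s_1$. Define also
\begin{equation}\label{ell}
\ell=-\frac{B^1_{13}+B^3_{11}}{m+m_1}-\frac{B^2_{23}+B^3_{22}}{m+m_2}.
\end{equation}
The following theorem bounds both terms in~\eqref{eq_f} from below.

\begin{theorem}\label{thm_local}
Let $\varphi$ be harmonic and triangular, and assume that $\Ric(h)\ge0$. There are absolute constants $\epsilon_0,C>0$ such that the following statements hold at every point:
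\begin{enumerate}
\item $q\ge\frac16\Ric_3\delta^2$ and $q\ge(1-3\epsilon)\Ric_3s_1^2$.
\item $\Gamma\ge\frac13|\nabla f|^2$.
\item If $\epsilon\le\epsilon_0$, then $\Gamma\ge\ell\,e_3(f)-\frac14\ell^2-C\epsilon\,s_1^{-2}|\nabla d\varphi|^2$.
\end{enumerate}
\end{theorem}

We prove these statements in the next three subsections. The third one is responsible for the value of the constant in~\eqref{pinch}.

\subsection{The curvature term}

Set
\[
J=s_1s_2s_3,\qquad \Pi=mm_1m_2m_3=2\sum_{i<k}s_i^2s_k^2-\sum_is_i^4.
\]
By Heron's formula, $\delta^2=4J^2/\Pi$. Consequently,
\begin{equation}\label{U}
U:=F-\frac1m=\frac{(m_1+m_2)(m_1+m_3)(m_2+m_3)}{\Pi}=\frac{8J}{\Pi}=\frac{2\delta^2}{J}.
\end{equation}

\begin{lemma}\label{lem_q}
Put $\theta=(mF)^{-1}$ and $a_{ik}=s_is_k(s_i+s_k)$. Then
\begin{equation}\label{q}
q=(1-\theta)\sum_{i=1}^3\Ric_i(\delta^2-s_i^2)+\frac\theta m\sum_{i<k}K_{ik}a_{ik}.
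\end{equation}
\end{lemma}

\begin{proof}
For $\{i,j,k\}=\{1,2,3\}$, we have $s_i\partial_i\log U=1-4s_i^2(s_j^2+s_k^2-s_i^2)/\Pi$. This gives
\[
\big(s_k^2s_i\partial_i+s_i^2s_k\partial_k\big)\log U=s_i^2+s_k^2-2\delta^2.
\]
Since $\Ric_i=K_{ij}+K_{ik}$, it follows that $\mathcal RU=U\sum_i\Ric_i(\delta^2-s_i^2)$. Also, $\mathcal Rm=-\sum_{i<k}K_{ik}a_{ik}$. It remains to use $F=U+1/m$ and $U/F=1-\theta$.
\end{proof}

\begin{proof}[Proof of statement~1]
In the second sum in~\eqref{q}, substitute $K_{ik}=\frac12(\Ric_i+\Ric_k-\Ric_j)$. The coefficient of $\Ric_i$ becomes $\frac12(a_{ij}+a_{ik}-a_{jk})$. Because $a_{12}\ge a_{13}\ge a_{23}>0$, it is positive for $i=1,2$. For $i=3$, it is at least $-\frac12a_{12}\ge-\frac12ms_1^2$. Hence
\[
q\ge\Ric_3\big((1-\theta)(\delta^2-s_3^2)-\tfrac12\theta s_1^2\big).
\]
The smallest angle of a triangle is at most $\pi/3$, so $s_3^2\le\frac34\delta^2$. Together with $\theta\le\frac19$ and $s_1\le\delta$, this proves the first inequality. The second follows from $\delta\ge s_1$ and the bound $\theta\le\epsilon$ implied by~\eqref{elem}.
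\end{proof}

\subsection{The second-order term}

Write $Y^k=D(\nabla_kd\varphi)$. Fix $n\in\{1,2,3\}$, and let $i$ and $j$ be the other two indices, in either order. Define
\[
u_i=B^i_{in}+B^n_{ii},\qquad p_i=B^j_{jn}-B^n_{jj},\qquad y_k=Y^n_{kk}.
\]
These quantities depend on $n$. The definition of $D$ and formulas~\eqref{sym} imply
\begin{equation}\label{rel}
Y^i_{in}=u_i,\qquad Y^j_{i0}=\pm p_i,\qquad y_i=u_i-p_i,\qquad y_n=-u_i-u_j,\qquad Y^n_{00}=p_i+p_j.
\end{equation}
With $c_1=B^1_{23}$, $c_2=B^2_{13}$ and $c_3=B^3_{12}$, we also have $Y^n_{ij}=c_i+c_j$ and $Y^i_{i0}=\pm(c_j-c_n)$. Collecting the 36 terms given by Lemma~\ref{lem_der}, we find
\[
\sum_{k=1}^3F''(\nabla_kd\varphi,\nabla_kd\varphi)=2(H_0+H_1+H_2+H_3),
\]
where
\begin{align}
H_0&=\sum_{(i,j,n)\ \mathrm{cyclic}}\frac1{m_i^2}\bigg(\frac{(c_i+c_j)^2}{m_j}+\frac{(c_i+c_n)^2}{m_n}-\frac{(c_j-c_n)^2}{m+m_i}\bigg),\notag\\
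H_n&=\sum_{i\ne n}\frac1{m_i^2}\bigg(\frac{y_i^2}{m_i}+\frac{u_i^2}{m_n}-\frac{(u_i-y_i)^2}{m+m_i}\bigg)+\frac1{m_n^2}\bigg(\frac{y_n^2}{m_n}+\sum_{i\ne n}\frac{u_i^2}{m_i}\bigg).\label{Hn}
\end{align}
The Cauchy--Schwarz inequality and $m_j+m_n<m+m_i$ show that $H_0\ge0$. Thus,
\begin{equation}\label{Gamman}
\Gamma\ge\Gamma_1+\Gamma_2+\Gamma_3,\qquad \Gamma_n=\frac{2H_n}F-e_n(f)^2.
\end{equation}

\begin{proof}[Proof of statement~2]
Since $m+m_i=m_n+(2m_i+m_j)$,
\[
\frac{(u_i-y_i)^2}{m+m_i}\le\frac{u_i^2}{m_n}+\frac{y_i^2}{2m_i+m_j}.
\]
Therefore,
\[
H_n\ge\sum_{i\ne n}\frac{(m_i+m_j)\,y_i^2}{m_i^3(2m_i+m_j)}+\frac{y_n^2}{m_n^3}.
\]
By Lemma~\ref{lem_der}, $e_n(F)=\sum_ky_k/m_k^2$. Another application of the Cauchy--Schwarz inequality yields
\[
e_n(F)^2\le H_n\bigg(\sum_{i\ne n}\frac{2m_i+m_j}{m_i(m_i+m_j)}+\frac1{m_n}\bigg)=H_n\Big(F+\frac2{m_i+m_j}\Big)\le\tfrac32FH_n.
\]
This means $\Gamma_n\ge\frac13e_n(f)^2$ for each $n$.
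\end{proof}

\subsection{Thin triangles}

The remaining statement rests on an elementary inequality.

\begin{lemma}\label{lem_quad}
Let $\omega_1,\omega_2>0$ satisfy $\omega_1+\omega_2=1$. Given $x_1,x_2,z_1,z_2\in\mathbb R$, put $\bar x=\omega_1x_1+\omega_2x_2$ and
\[
Q=2\sum_{i=1}^2\omega_i\Big(x_i^2+2x_iz_i+\Big(3+\frac{\omega_i}{\omega_j}\Big)z_i^2\Big)-\bar x^2,
\]
where $j=3-i$. If $\ell=-z_1-z_2$, then $Q\ge\ell\bar x-\frac14\ell^2$.
\end{lemma}

\begin{proof}
Denote $\bar z=\omega_1z_1+\omega_2z_2$, $t=\omega_1\omega_2\le\frac14$ and $T=\omega_1^2z_1^2/\omega_2+\omega_2^2z_2^2/\omega_1$. Completing squares,
\[
Q=(\bar x+2\bar z)^2+2t(x_1-x_2+z_1-z_2)^2+2\bar z^2+4t(z_1-z_2)^2+2T.
\]
Now, $(\bar x+2\bar z)^2\ge\ell(\bar x+2\bar z)-\frac14\ell^2$ and $\ell\bar z+\bar z^2=-t(z_1-z_2)^2-z_1z_2$. It follows that
\[
\tfrac12\big(Q-\ell\bar x+\tfrac14\ell^2\big)\ge\Big(t+\frac{\omega_1^2}{\omega_2}\Big)z_1^2+\Big(t+\frac{\omega_2^2}{\omega_1}\Big)z_2^2-(1+2t)z_1z_2.
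\]
The coefficients of $z_1^2$ and $z_2^2$ have product $(1-t)^2$. The right-hand side is nonnegative because $2(1-t)\ge1+2t$.
\end{proof}

\begin{proof}[Proof of statement~3]
Take $n=3$ in~\eqref{Hn}. For $\{i,j\}=\{1,2\}$, set
\[
x_i=\frac{y_i}{m_i},\qquad z_i=\frac{u_i}{m+m_i},\qquad \omega_i=\frac{m_j}{m_1+m_2},\qquad X=\omega_1x_1^2+\omega_2x_2^2,\qquad Z=z_1^2+z_2^2.
\]
Then $\ell$ in~\eqref{ell} equals $-z_1-z_2$. The coefficient of $u_i^2/m_i^2$ in $H_3$ is
\[
\frac1{m_3}-\frac1{m+m_i}+\frac{m_i}{m_3^2}=\frac{2m_i+m_j}{m_3(m+m_i)}+\frac{m_i}{m_3^2}\ge\frac{3m_i+m_j}{(m+m_i)^2}.
\]
Discarding the term with $y_3^2$ and using $m_i/(m+m_i)\le\epsilon$, we obtain
\[
H_3\ge\sum_{i=1}^2\frac1{m_i}\Big((1-\epsilon)x_i^2+2x_iz_i+\Big(3+\frac{\omega_i}{\omega_j}\Big)z_i^2\Big).
\]
By~\eqref{elem}, the number $\beta=(m_1^{-1}+m_2^{-1})/F=1-(m_3F)^{-1}$ lies in $[1-\epsilon,1]$. Also, \eqref{rel} and~\eqref{elem} give $|y_3|\le6m_3(|z_1|+|z_2|)$. Since $e_3(f)=\beta\bar x+y_3/(m_3^2F)$ and $\bar x^2\le X$,
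\begin{equation}\label{f3}
|e_3(f)-\bar x|\le C\epsilon\sqrt{X+Z}.
\end{equation}
With $Q$ as in Lemma~\ref{lem_quad}, we deduce that
\[
\Gamma_3\ge\beta(Q+\bar x^2)-2\epsilon X-e_3(f)^2\ge\beta Q-C\epsilon(X+Z).
\]
The quantity $P=Q-\ell\bar x+\frac14\ell^2$ is nonnegative by that lemma. The definition of $Q$ implies $Q\ge\frac12X-2Z$, whence $X\le4P+CZ$. Using~\eqref{f3} again, we arrive at
\[
\Gamma_3-\ell\,e_3(f)+\tfrac14\ell^2\ge(1-\epsilon)P-C\epsilon(X+Z)\ge(1-C\epsilon)P-C\epsilon Z.
\]
For small $\epsilon$, the first term on the right is nonnegative. Finally, $Z\le Cs_1^{-2}|\nabla d\varphi|^2$ and $\Gamma_1,\Gamma_2\ge0$, so the claim follows from~\eqref{Gamman}.
\end{proof}

\section{Uniqueness for round targets}\label{sec_round}

The next result will allow us to compute a degree.

\begin{theorem}\label{thm_round}
If $h$ has constant curvature~$1$, then every triangular harmonic map $\varphi:\mathbb S^3\to(N,h)$ is a local isometry.
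\end{theorem}

\begin{proof}
Lemma~\ref{lem_der} and~\eqref{rel} show that $e_n(m)=p_i+p_j$. For each $n$,
\[
\frac{p_i^2}{m+m_i}+\frac{p_j^2}{m+m_j}\ge\frac{(p_i+p_j)^2}{2m+m_i+m_j}\ge\frac{e_n(m)^2}{3m}.
\]
Summing over $n$, we see that $\sum_km''(\nabla_kd\varphi,\nabla_kd\varphi)\ge\frac2{3m}|\nabla m|^2$. By~\eqref{bochner},
\[
\Delta\log m\ge-\tfrac13|\nabla\log m|^2+2-\frac1m\sum_{i<k}a_{ik}.
\]
Consider a point where $mF$ attains its maximum. There, $\nabla\log m=-\nabla f$. Formulas~\eqref{eq_f} and~\eqref{q} and statement~2 of Theorem~\ref{thm_local} yield
\[
0\ge\Delta\log(mF)\ge(1-\theta)\bigg(2\sum_i(\delta^2-s_i^2)-\frac1m\sum_{i<k}a_{ik}\bigg).
\]
Every triangle satisfies $\sum_is_i^2\le\frac94\delta^2$. Hence the first term in the brackets is at least $\frac23\sum_is_i^2$. On the other hand,
\[
\frac1m\sum_{i<k}a_{ik}=\sum_is_i^2-\frac1m\sum_is_i^3\le\tfrac23\sum_is_i^2,
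\]
with equality only if $s_1=s_2=s_3$. Thus, the maximum of $mF$ is~9. By~\eqref{elem}, the singular values coincide everywhere, that is, $\varphi^*h=s_1^2g$.

The stress-energy tensor $|d\varphi|^2g-2\varphi^*h$ of a harmonic map is divergence-free. Here it equals $s_1^2g$, so $s_1$ is constant. Comparing curvatures, we get $s_1=1$.
\end{proof}

\section{Existence for pinched metrics}\label{sec_exist}

From now on, $N$ is closed and connected. Taking the trace of~\eqref{pinch} shows that $S(h)>0$, and hence $\Ric(h)>0$. Our main theorem reads as follows.

\begin{theorem}\label{thm_main}
Let $h$ be a metric on a closed connected three-manifold $N$ with $\Ric(h)>\frac1{10}S(h)h$. There exists a metric $g$ on $N$ of constant curvature~$1$, invariant under all isometries of $h$, such that the identity $(N,g)\to(N,h)$ is harmonic and triangular.
\end{theorem}

Composition with the Riemannian covering $\mathbb S^3\to(N,g)$ produces the result announced in the introduction.

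\begin{cor}\label{cor}
Under the same assumptions, there is a harmonic covering map $\mathbb S^3\to(N,h)$. In particular, both generators of $\pi_3(N)\cong\mathbb Z$ are represented by harmonic maps from the round sphere.
\end{cor}

\begin{remark}
Condition~\eqref{pinch} says that $K_{12}<4(K_{13}+K_{23})$ in every orthonormal basis. For a strictly convex hypersurface in $\mathbb R^4$, it means that each principal radius of curvature is less than four times the sum of the other two.
\end{remark}

To prove Theorem~\ref{thm_main}, we first show that triangular harmonic maps form a compact set. We then deform $h$ to a round metric and apply Leray--Schauder theory.

\subsection{A priori estimates}

Let $(h_j)$ be a sequence of metrics on $N$ that converges smoothly to a metric $h$ satisfying~\eqref{pinch}. Let $\varphi_j:\mathbb S^3\to(N,h_j)$ be triangular harmonic maps. We may assume that the Ricci curvatures of the $h_j$ have a common positive lower bound. Theorem~\ref{thm_local} and~\eqref{eq_f} then give
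\begin{equation}\label{super}
\Delta f_j\ge\tfrac13|\nabla f_j|^2+c\,\delta_j^2-2,
\end{equation}
with $c>0$ independent of $j$. Multiply by $\eta^2$ and integrate by parts. Since $|d\varphi_j|^2\le3\delta_j^2$, the result is
\begin{equation}\label{stab}
\int_{\mathbb S^3}\eta^2\big(|\nabla f_j|^2+\delta_j^2+|d\varphi_j|^2\big)\le C\int_{\mathbb S^3}\big(\eta^2+|\nabla\eta|^2\big)
\end{equation}
for all Lipschitz $\eta$. In particular, every ball $B_r$ of radius $r\le1$ satisfies
\begin{equation}\label{growth}
\int_{B_r}\big(|\nabla f_j|^2+|d\varphi_j|^2\big)\le Cr.
\end{equation}

We will need Schoen's small-energy estimate~\cite[Theorem~2.2]{Schoen}. It provides $\epsilon_1,C>0$, independent of $j$, such that for $r\le1$,
\begin{equation}\label{epsreg}
\frac1r\int_{B_r}|d\varphi_j|^2\le\epsilon_1\qquad\text{implies}\qquad\sup_{B_{r/2}}|d\varphi_j|\le\frac Cr.
\end{equation}
Steps 1 and 2 of the next proof adapt the blow-up analysis of stationary and stable maps in~\cite{Lin,HW}, with~\eqref{stab} in the role of the stability inequality.

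\begin{lemma}\label{lem_grad}
The sequence $\sup|d\varphi_j|$ is bounded.
\end{lemma}

\begin{proof}
\textit{Step 1.} Assume the contrary. After passing to a subsequence and rotating $\mathbb S^3$, we may suppose that $|d\varphi_j|$ attains its maximum $\lambda_j^{-1}\to\infty$ at a fixed point~$p$. Let $r$ be the distance from $p$, and let balls be centred at $p$. Define
\[
\Theta_j(r)=\frac1{\sin r}\int_{B_r}|d\varphi_j|^2,\qquad r\in(0,1].
\]
Pairing the stress-energy tensor with the conformal vector field $\sin r\,\partial_r$ yields the monotonicity formula
\[
\Theta_j'(r)\ge\frac2{\sin r}\int_{\partial B_r}|\partial_r\varphi_j|^2.
\]
By~\eqref{growth}, $\Theta_j\le C$. By~\eqref{epsreg}, there is $C_1$ such that $\Theta_j(r)\ge\epsilon_1$ for $r\ge C_1\lambda_j$. The pigeonhole principle gives $r_j\to0$ and $L_j\to\infty$ with
\[
[r_j/L_j,L_jr_j]\subset\big[C_1\lambda_j,\sqrt{\lambda_j}\,\big],\qquad \Theta_j(L_jr_j)-\Theta_j(r_j/L_j)\to0.
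\]

Put $\psi_j(x)=\varphi_j(\exp_p(r_jx))$. This map is harmonic and triangular for a metric of constant curvature $r_j^2$ on a large ball in $\mathbb R^3$. These metrics converge smoothly to the Euclidean one. For the rest of the proof, $r=|x|$, and $f_j$ is the function associated with $\psi_j$. It differs from the pull-back of the previous $f_j$ by a constant. The monotonicity formula shows that
\begin{equation}\label{radial}
\partial_r\psi_j\to0\qquad\text{in }L^2_{\rm loc}(\mathbb R^3\setminus\{0\}).
\end{equation}
In view of~\eqref{growth}, we may assume that the measures $|d\psi_j|^2\,d\vol$ converge weakly to a measure $\mu$ and that $\nabla f_j$ converges weakly in $L^2_{\rm loc}(\mathbb R^3)$ to a vector field $V$. The lower bound on $\Theta_j$ gives $\mu\ne0$. Formulas~\eqref{growth} and~\eqref{stab} give
\begin{equation}\label{limit}
\mu(B_R)+\int_{B_R}|V|^2\le CR,\qquad \int\eta^2\,d\mu\le C\int|\nabla\eta|^2
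\end{equation}
for all $R>0$ and all compactly supported Lipschitz $\eta$.
\vspace{5pt}

\noindent\textit{Step 2.} We claim that a subsequence of $\psi_j$ converges smoothly away from the origin. Take $\chi\in C_c^\infty(\mathbb R^3\setminus\{0\})$ and pair the stress-energy tensor of $\psi_j$ with the vector field $\chi(x)x$. Using~\eqref{radial} in the limit, we obtain
\[
\int(\chi+x\cdot\nabla\chi)\,d\mu=0.
\]
Consequently, $\int\lambda\chi(\lambda x)\,d\mu$ is independent of $\lambda>0$. Since $\mu(\{0\})=0$, it follows that $\mu=dr\otimes\mu_0$ in polar coordinates, with $\mu_0$ a finite measure on $\mathbb S^2$. A line segment in $\mathbb R^3$ has zero capacity, so it is $\mu$-null by~\eqref{limit}. Thus, $\mu_0$ has no atoms. This implies
\[
\lim_{R\to0}R^{-1}\mu\big(\overline{B_R(x)}\big)=0,\qquad x\ne0.
\]
Now~\eqref{epsreg} and elliptic regularity prove the claim.

By~\eqref{radial}, the limit has the form $\psi(x)=\sigma(x/|x|)$ for a harmonic map $\sigma:\mathbb S^2\to(N,h)$. This map is nonconstant because $\mu\ne0$. Hence it is a conformal minimal immersion with finitely many branch points; see~\cite{SaU}. Denote its area form by $dA$ and its unit normal, defined up to sign, by $\nu$. Our goal is to estimate
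\[
I=\int_{\mathbb S^2}\Ric(h)(\nu,\nu)\,dA
\]
in two incompatible ways.
\vspace{5pt}

\noindent\textit{Step 3.} Let $\Omega$ be the complement of the closed rays from the origin through the branch points. On $\Omega$, the singular values of $d\psi$ are $s,s,0$, where $r^2s^2=\frac12|d\sigma|^2>0$. In any pair of bases diagonalising $d\psi$, we have $e_3=\pm\partial_r$ and $\bar e_3=\pm\nu$. Homogeneity gives
\[
\nabla d\psi(\partial_r,\partial_r)=0,\qquad \nabla d\psi(e,\partial_r)=-\frac1r\,d\psi(e)\quad\text{for }e\perp\partial_r.
\]
If $e_3=\partial_r$, this means that $B^1_{13}=B^2_{23}=-s/r$ and $B^3_{11}+B^3_{22}=-B^3_{33}=0$. Also, $m+m_1=m+m_2=2s$. The vector $\ell e_3$ does not depend on the sign of $e_3$. We conclude that the quantities associated with $\psi_j$ satisfy
\[
\epsilon\to0,\qquad \ell e_3\to\frac1r\partial_r,\qquad \Ric_3s_1^2\to\Ric(h)(\nu,\nu)s^2
\]
uniformly on compact subsets of $\Omega$. On each such subset, \eqref{eq_f} and statements 1 and 3 of Theorem~\ref{thm_local} yield
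\[
\Delta f_j\ge\frac{\partial_rf_j}r-\frac1{4r^2}+\Ric(h)(\nu,\nu)s^2-o(1)\big(1+|\nabla f_j|\big).
\]
Therefore, in the sense of distributions on $\Omega$,
\begin{equation}\label{divV}
\dv V\ge\frac{V\cdot\partial_r}r-\frac1{4r^2}+\Ric(h)(\nu,\nu)s^2.
\end{equation}
We also know that $\Delta f_j\ge-2r_j^2$ everywhere, so $\dv V$ is a nonnegative measure on $\mathbb R^3$. The right-hand side of~\eqref{divV} is locally integrable away from the origin, and the complement of $\Omega$ is Lebesgue-null. Hence~\eqref{divV} holds on all of $\mathbb R^3\setminus\{0\}$.

Test it against $r^{-1}\chi(\log r)$, where $\chi\in C_c^\infty(\mathbb R)$ is nonnegative. The terms containing $\chi\,V\cdot\partial_r$ cancel, leaving
\[
-\int_{\mathbb R^3}\chi'(\log r)\frac{V\cdot\partial_r}{r^2}\,dx\ge(I-\pi)\int_{\mathbb R}\chi(t)\,dt.
\]
By~\eqref{limit} and the Cauchy--Schwarz inequality, the integral of $r^{-2}|V|$ over the shell $\{t\le\log r\le t+1\}$ is bounded independently of $t$. Choose $\chi$ equal to 1 on $[0,T]$, supported in $[-1,T+1]$, with $|\chi'|\le2$. Letting $T\to\infty$, we obtain $I\le\pi$.
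\vspace{5pt}

\noindent\textit{Step 4.} Let $K$ be the Gauss curvature of $\sigma^*h$. Since $\sigma$ is minimal, the Gauss equation and~\eqref{pinch} give
\[
K\le\tfrac12S(h)-\Ric(h)(\nu,\nu)<4\Ric(h)(\nu,\nu).
\]
By the Gauss--Bonnet formula, $\int K\,dA$ equals $4\pi$ plus $2\pi$ times the total branching order. Thus, $I>\pi$, which contradicts Step~3.
\end{proof}

\begin{lemma}\label{lem_cpt}
A subsequence of $(\varphi_j)$ converges smoothly to a triangular harmonic map.
\end{lemma}

\begin{proof}
Lemma~\ref{lem_grad} and elliptic regularity give smooth subconvergence. By~\eqref{elem}, it suffices to bound $F_j$ from above. Set $v_j=F_j^{-1/3}$. Inequality~\eqref{super} implies $(-\Delta+\frac23)v_j\ge0$. The Green's function of $-\Delta+\frac23$ on $\mathbb S^3$ has a positive lower bound, so
\[
\min v_j\ge C^{-1}\int_{\mathbb S^3}\big(-\Delta+\tfrac23\big)v_j=\tfrac23C^{-1}\int_{\mathbb S^3}v_j.
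\]
Formula~\eqref{U} and $U\ge\frac89F$ show that the Jacobian of $\varphi_j$ satisfies $J_j\le\frac94\delta_j^2v_j^3$. By Lemma~\ref{lem_grad} and~\eqref{elem}, both $J_j$ and $v_j$ are uniformly bounded. Since $\varphi_j$ is a covering,
\[
\vol(N,h_j)\le\int J_j\le C\int J_j^{1/2}\le C\Big(\int\delta_j^2\Big)^{1/2}\Big(\int v_j^3\Big)^{1/2}\le C\Big(\int v_j\Big)^{1/2}.
\]
The last step uses~\eqref{stab} with $\eta=1$. We conclude that $\min v_j$ stays away from~0.
\end{proof}

\subsection{The equation for the domain metric}

Harmonic maps from $\mathbb S^3$ come in $O(4)$-orbits. To remove this degeneracy, we treat the domain metric as the unknown. Given metrics $g$ and $h$ on $N$, let $W=W(g,h)$ be minus the tension field of the identity $(N,g)\to(N,h)$. Consider the operator
\[
\mathcal P_h(g)=-2\Ric(g)+\mathcal L_Wg+4g
\]
obtained from DeTurck's trick~\cite{DeTurck}. If $\nabla^0$ is the Levi-Civita connection of a fixed metric, then
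\begin{equation}\label{deturck}
\mathcal P_h(g)=g^{ab}\nabla^0_a\nabla^0_bg+\mathcal B_h(g,\nabla^0g),
\end{equation}
where $\mathcal B_h$ is a smooth function of its arguments and of the 2-jet of $h$; see~\cite[Lemma~2.1]{Shi}. In particular, every $C^{2,\alpha}$ metric with $\mathcal P_h(g)=0$ is smooth.

\begin{lemma}\label{lem_eq}
The equality $\mathcal P_h(g)=0$ holds if and only if $g$ has constant curvature~$1$ and the identity $(N,g)\to(N,h)$ is harmonic.
\end{lemma}

\begin{proof}
The ``if'' part is clear. If $\mathcal P_h(g)=0$, then $g$ is a Ricci soliton. By Ivey's theorem~\cite{Ivey}, every Ricci soliton on a closed three-manifold has constant curvature. So $\Ric(g)=\lambda g$ and $\mathcal L_Wg=2(\lambda-2)g$ for some $\lambda\in\mathbb R$. Integrating the trace, we find that $\lambda=2$ and that $W$ is a Killing field of $g$. The maps $(N,g)\to(N,h)$ in the flow of $W$ therefore all have the same energy. The derivative of this energy at the identity is $\int_Nh(W,W)\,d\vol_g$, whence $W=0$.
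\end{proof}

\begin{lemma}\label{lem_lin}
If $h_0$ has constant curvature~$1$, then the linearisation of $\mathcal P_{h_0}$ at $g=h_0$ is injective.
\end{lemma}

\begin{proof}
The linearisation is $\Delta_L+4$, where $\Delta_L$ is the Lichnerowicz Laplacian. It sends a symmetric tensor field $k$ to $\Delta k-2k+2(\tr k)h_0$. Thus, it acts as $\Delta-2$ on trace-free tensor fields and as $\Delta+4$ on multiples of $h_0$. The eigenvalues of $-\Delta$ on functions have the form $l(l+2)$ with $l\in\mathbb Z$, and none of them equals~4.
\end{proof}

\subsection{The degree argument}

We use two results of Hamilton's~\cite{Ham}. First, on a closed three-manifold with $S>0$, the Ricci flow preserves the inequality $\Ric\ge aSg$ for each $a\in[0,\frac13]$. Second, if $\Ric>0$ initially, the normalised flow converges smoothly to a metric of constant positive curvature.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
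\textit{Step 1.} Let $G$ be the isometry group of $h$. Run the normalised Ricci flow from $h$, reverse and reparametrise time, and rescale. This produces a path $(h_t)_{t\in[0,1]}$, continuous in the smooth topology, such that $h_1=h$ and $h_0$ has constant curvature~1. Each $h_t$ satisfies~\eqref{pinch}. By uniqueness for the flow, each $h_t$ is $G$-invariant. We take $\nabla^0$ in~\eqref{deturck} to be the connection of $h_0$.

Fix $\alpha\in(0,1)$. Let $\mathfrak X$ be the Banach space of $G$-invariant symmetric $(0,2)$-tensor fields of class $C^{1,\alpha}$. For a metric $g\in\mathfrak X$, define $\mathcal K_t(g)$ as the solution $k$ of
\[
g^{ab}\nabla^0_a\nabla^0_bk-k=-\mathcal B_{h_t}(g,\nabla^0g)-g.
\]
The maximum principle applied to $|k|_{h_0}^2$ and Schauder theory show that this equation has a unique solution in $C^{2,\alpha}$. By uniqueness, it is $G$-invariant. The map $(t,g)\mapsto\mathcal K_t(g)\in\mathfrak X$ is continuous, and it is compact on every bounded set of uniformly positive metrics. Its fixed points are the $G$-invariant solutions of $\mathcal P_{h_t}(g)=0$.
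\vspace{5pt}

\noindent\textit{Step 2.} Denote by $w(t,g)$ the minimum over $N$ of $s_2+s_3-s_1$ for the identity $(N,g)\to(N,h_t)$. Let $\mathcal Z$ be the set of pairs $(t,g)$ with $\mathcal K_t(g)=g$ and $w(t,g)>0$. Consider a sequence $(t_j,g_j)$ in $\mathcal Z$ with $t_j$ convergent. By Lemma~\ref{lem_eq}, there are Riemannian coverings $\varphi_j:\mathbb S^3\to(N,g_j)$, and they are harmonic and triangular as maps to $(N,h_{t_j})$. By Lemma~\ref{lem_cpt}, a subsequence converges smoothly to a triangular map, which is a local diffeomorphism. Locally, $g_j$ is the push-forward of the round metric by $\varphi_j$. Along the subsequence, $g_j$ is therefore bounded in $\mathfrak X$ and uniformly positive, and $w(t_j,g_j)$ stays away from~0.

It follows that, for some $\Lambda>0$, the set $\mathcal Z$ is contained in the bounded open set
\[
\mathcal O=\big\{(t,g)\in[0,1]\times\mathfrak X\,\big|\,\|g\|_{\mathfrak X}<\Lambda,\ g>\Lambda^{-1}h_0,\ w(t,g)>\Lambda^{-1}\big\}.
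\]
Any fixed point in the closure of $\mathcal O$ has $w>0$ and hence lies in $\mathcal Z\subset\mathcal O$. Thus, there are none on the boundary. By homotopy invariance, the Leray--Schauder degree of $\mathrm{Id}-\mathcal K_t$ on the slice $\mathcal O_t$ is independent of $t$; see~\cite[Chapter~2]{Deimling}.
\vspace{5pt}

\noindent\textit{Step 3.} Theorem~\ref{thm_round} shows that $h_0$ is the only fixed point of $\mathcal K_0$ in $\mathcal O_0$. The derivative of $\mathrm{Id}-\mathcal K_0$ at $h_0$ is the composition of the linearisation of $\mathcal P_{h_0}$ with $(\Delta-1)^{-1}$. It is injective by Lemma~\ref{lem_lin}, so the degree is $\pm1$. Consequently, $\mathcal K_1$ has a fixed point $g\in\mathcal O_1$. By Lemma~\ref{lem_eq}, this metric has all the required properties.
\end{proof}

\section{Non-existence for long ellipsoids}\label{sec_ell}

For $b\ge1$, consider the ellipsoid
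\[
N_b=\{(x,z)\in\mathbb R^3\times\mathbb R\,|\,|x|^2+z^2/b^2=1\}
\]
with its induced metric $h$. The group $O(3)\times\mathbb Z_2$ acts on it by isometries. Obstructions to equivariant harmonic maps involving ellipsoids go back to Smith~\cite{Smith} and were studied by Eells--Ratto~\cite{ER}. The value $b^2=8$ is Baldes's threshold for the stability of the equator map~\cite{Baldes}. We include a direct proof of what we need.

\begin{theorem}\label{thm_sharp}
If $b^2=8$, then $\Ric(h)\ge\frac1{10}S(h)h$. However, $N_b$ carries no $O(3)\times\mathbb Z_2$-invariant metric $g$ of constant curvature~$1$ for which the identity $(N_b,g)\to(N_b,h)$ is harmonic.
\end{theorem}

\begin{proof}
Write $|x|=\cos\phi$, $z=b\sin\phi$ and $\gamma^2=\sin^2\phi+b^2\cos^2\phi\in[1,b^2]$. The sectional curvature of the planes tangent to the $O(3)$-orbits is $K_{\rm tan}=b^2/\gamma^2$, and that of the radial planes is $K_{\rm rad}=b^2/\gamma^4$. The smallest Ricci eigenvalue is $2K_{\rm rad}$, while $S(h)=4K_{\rm rad}+2K_{\rm tan}$. The first assertion is thus equivalent to $K_{\rm tan}\le8K_{\rm rad}$, which holds because $\gamma^2\le8$.

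On the half $\{z\ge0\}$, we have $h=dt^2+y(t)^2g_{\mathbb S^2}$, where $t$ is the distance from the equator and $y=\cos\phi$. Since $dt=\gamma\,d\phi$ and $z\le t$,
\[
-y\frac{dy}{dt}=\frac{\cos\phi\sin\phi}\gamma\le\frac{\sin\phi}b=\frac z{b^2}\le\frac t8.
\]
Suppose that $g$ exists. Its invariance implies that $g=dr^2+\sin^2r\,g_{\mathbb S^2}$ on this half, with $r=0$ at the pole and $r=\pi/2$ on the equator. As a function of $r$, the coordinate $t$ has bounded derivative, is positive on $[0,\pi/2)$ and vanishes at $\pi/2$. The harmonic map equation gives
\[
\Delta t=\frac{2y}{\sin^2r}\frac{dy}{dt}\ge-\frac t{4\sin^2r}.
\]
The function $\xi=\cos r/\sqrt{\sin r}$ solves
\[
\Delta\xi=-\frac\xi{4\sin^2r}-\frac54\xi.
\]
Therefore, the Wronskian $\sin^2r\,(\xi t'-t\xi')$ has derivative at least $\frac54\xi t\sin^2r>0$ on $(0,\pi/2)$. This is impossible, since it tends to 0 at both ends of the interval.
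\end{proof}

Theorem~\ref{thm_sharp} shows that the constant in Theorem~\ref{thm_main} cannot be lowered and that the strict inequality cannot be relaxed. It does not exclude harmonic maps of degree one onto $N_b$ with less symmetry. We do not know whether Corollary~\ref{cor} holds for all metrics of positive Ricci curvature.

\end{document}
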